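\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\EW}{\operatorname{{\mathbb C}{\mathit w}}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\wra}{\operatorname{wr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}

\title{Real algebraic links up to imaginary curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two real algebraic links of the same degree in projective $3$-space are shown to become rigidly isotopic, after pairs of conjugate lines without real points have been attached, if and only if they have the same topological type and the same encomplexed writhe. The proof cancels the $\db$-derivative of a smooth map by means of many small rational curves.

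The method works in all rationally connected ambient spaces. In a real rationally connected threefold, every link is isotopic to a real algebraic one, every knot is isotopic to a rational one, and flexible isotopies become algebraic after a curve without real points is added. For fibrations over a curve, the method proves the tight approximation property. Consequences include weak approximation for rationally connected varieties over complex function fields, and Lang's conjecture that the function field of a real curve without real points is $C_1$.
\end{abstract}

\maketitle

\section{Introduction}\label{intr}
The submanifold $\R P^3\subset\C P^3$ has codimension $3$. A surface can therefore be pushed off it, while a $1$-parameter family of surfaces in general cannot, and $H_2(\C P^3-\R P^3)$ has rank two. One coordinate on this group is the degree. Ekholm \cite{E} constructed a natural second coordinate, the \emph{shade number}. He proved that, for a real algebraic link, the sum of the shade number and a self-linking number is Viro's \emph{encomplexed writhe} $\EW$ \cite{V}. Thus $\EW$ is the homological obstruction to extending an isotopy of real parts to a deformation of complex curves which creates no new real points.

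Is there any other obstruction? We show that there is none, provided that curves without real points may be added to the link. Such curves do not affect the real part, but they supply enough parameters to make a smooth deformation algebraic, see \S\ref{Istab}.

The ambient spaces in \cite{E} are projective spaces and spheres. In more general ambient spaces, already the existence of real algebraic knots of a given type is a problem. We treat existence and isotopy in all rationally connected varieties, see \S\ref{Iamb}. The existence proof applies to sections of fibrations as well, and this has consequences outside knot theory, see \S\ref{Ifib}.

\subsection{Earlier work on real algebraic links}
Viro \cite{V} raised the question of how much is lost when rigid isotopy is replaced by smooth isotopy. Rigid isotopy classifications are known in low degree, by Bj\"orklund \cite{B1} and Mikhalkin and Orevkov \cite{MO1}, and for links of maximal writhe \cite{MO2}. Bj\"orklund \cite{B2} used the shade to classify \emph{flexible links}, which are smooth surfaces that imitate real algebraic curves. Our Proposition \ref{prpflex} is a version of his theorem. The new step is the passage from flexible to algebraic isotopies.

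\subsection{Earlier work on approximation}
Approximation of loops by real rational curves was proved for rational varieties by Bochnak and Kucharz \cite{BK}. Benoist and Wittenberg \cite{BW} introduced the tight approximation property and established it for several classes of rationally connected varieties. To our knowledge the general case has been open.

Attaching free rational curves in order to gain deformations is a technique of Koll\'ar, Miyaoka and Mori, see \cite{K}. The idea of cancelling a $\db$-derivative by many small bubbles is due to Donaldson \cite{D}, following Taubes. Gournay \cite{G} developed it into a Runge theorem for maps into almost complex manifolds. His statement is close to Theorem \ref{thmtight} for a product fibration over $\C$; see \cite{AF} for a discussion of its status. We use neither \cite{D} nor \cite{G}. We insert the bubbles by an exact formula, so that no analysis on them is needed. What remains is a semilinear Cauchy--Riemann equation with bounded coefficients. This is what allows real structures, singular fibers and parameters to be included.

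\section{Statements of main results}
In this section, stabilization is defined and the theorems are stated. The complex and real points of a real variety $V$ are denoted $\C V$ and $\R V$. Maps and sections which commute with complex conjugation are called \emph{real}.

\subsection{Links in projective space}\label{Istab}
A \emph{real algebraic link} is a nonsingular, geometrically irreducible real curve $V\subset P^3$. A \emph{rigid isotopy} is a continuous family of such curves. The link is \emph{dividing} if $\C V-\R V$ is disconnected. Then $\R V$ is oriented, up to a simultaneous reversal, as the boundary of a half of $\C V$. Two links have the same \emph{topological type} if they have the same genus, both or neither are dividing, and their real parts are isotopic in $\R P^3$. In the dividing case the isotopy is required to respect these orientations.

For $x,c\in\C^4$, let
$$
\Delta(x,c)=\det(\RE x,\IM x,\RE c,\IM c).
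$$
Then $\Delta(x,c)\ne0$ if and only if $x$ and $c$ span a projective line without real points. The sign of $\Delta$ depends only on the line, and we call the line \emph{positive} if $\Delta>0$. The positive lines form a connected family which is invariant under conjugation.

A link $V$ of degree $d$ and genus $g$ is the image of the map $[\sigma]$ given by a real section $\sigma$ of $L^{\oplus4}$, where $L=\mathcal O_V(1)$.

\begin{dfn}\label{dfnstab}
Let $d+2k\ge 2g+3$. Let $\tau$ be a real meromorphic section of $L^{\oplus4}$ with exactly $2k$ poles, all simple and non-real. Assume that, at each pole $p$, the residue of $\tau$ and $\sigma(p)$ span a positive line. A link obtained by a small generic real perturbation of the map $[\sigma+\mu\tau]$, for small $\mu>0$, is called a \emph{$k$-fold stabilization} of $V$.
\end{dfn}

Geometrically, $k$ pairs of conjugate positive lines are attached to $V$ and the nodes are smoothed. Stabilizations exist for all large $k$. They preserve the topological type, raise the degree by $2k$, and change $\EW$ by $\kappa k$, where $\kappa=\pm1$ is a universal sign, see Lemma \ref{lmastab}.

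\begin{thm}\label{thmlinks}
Two real algebraic links $V_0$ and $V_1$ of the same degree can be made rigidly isotopic by finitely many stabilizations if and only if they have the same topological type and $\EW(V_0)=\EW(V_1)$.
\end{thm}
\noindent
Theorem \ref{thmlinks} is proved in \S\ref{pflinks}.

\begin{rmk}
The proof applies stabilizations of the same sizes to both links. Hence a rigid isotopy invariant whose change under $k$-fold stabilization depends only on $k$ is a function of the degree, the topological type and $\EW$. The proof gives no bound for the number of lines, and it does not classify links in a fixed degree.
\end{rmk}

\subsection{Other ambient spaces}\label{Iamb}
A smooth projective variety is \emph{rationally connected} if, over an algebraic closure of the ground field, two general points lie on a rational curve. Rational varieties and Fano varieties are examples.

Let $X$ be a smooth real variety, and let $B$ be a smooth projective, geometrically connected real curve. A \emph{flexible curve} is a smooth real map $u\colon\C B\to\C X$ which is holomorphic near $\R B$, embeds $\R B$, and satisfies $u^{-1}(\R X)=\R B$. A holomorphic flexible curve is a morphism \emph{without real singularities}. A \emph{path} of flexible curves is a smooth family $u_t$, $0\le t\le1$, whose members are holomorphic on a common neighborhood of $\R B$.

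We adapt a term from \cite{E}. A continuous path of effective real $1$-cycles is a \emph{weak rigid isotopy} if, near $\R X$, the cycles are nonsingular reduced curves whose real parts move by an isotopy.

\begin{thm}\label{thmamb}
Let $X$ be a smooth projective rationally connected real variety of dimension at least $3$.
\begin{itemize}
\item[(a)] Every smooth embedding $\R B\to\R X$ is a $C^\infty$-limit of restrictions of real morphisms $B\to X$ without real singularities.
\item[(b)] Let $f_0,f_1\colon B\to X$ be real morphisms which are joined by a path of flexible curves. Then there is an effective real $1$-cycle $W$ without real points such that $f_{0*}[B]+W$ and $f_{1*}[B]+W$ are weakly rigidly isotopic.
\end{itemize}
\end{thm}
\noindent
Theorem \ref{thmamb} is proved in \S\ref{pfamb}. By (a), every link in $\R X$ is isotopic to the real part of an algebraic curve without real singularities. For a knot, the curve can be taken rational.

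\subsection{Sections of fibrations}\label{Ifib}
In the next theorem the ground field is $\R$ or $\C$. Over $\C$, all conditions which refer to conjugation are to be omitted.

\begin{thm}\label{thmtight}
Let $\pi\colon\XX\to B$ be a morphism from a smooth projective variety onto $B$, with rationally connected generic fiber. Let $K\subset\C B$ be a compact conjugation invariant set containing $\R B$, and let $u$ be a real holomorphic section of $\pi$ over a neighborhood of $K$. Let $b_1,\dots,b_m\in K$ and $r\ge0$.

Then there is a sequence of real algebraic sections of $\pi$ which have the same $r$-jets as $u$ at $b_1,\dots,b_m$, and which converge to $u$ uniformly on a neighborhood of $K$.
\end{thm}
\noindent
Theorem \ref{thmtight} is proved in \S\ref{pftight}. This is the tight approximation property studied in \cite{BW}.

\begin{cor}\label{corfields}
\begin{itemize}
\item[(a)] Smooth projective rationally connected varieties over the function field of a complex curve satisfy weak approximation at all places.
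\item[(b)] If $B$ is a real curve with $\R B=\emptyset$, then every smooth projective rationally connected variety over the function field $\R(B)$ has a rational point. In particular, $\R(B)$ is a $C_1$ field.
\item[(c)] If $X$ is a smooth projective rationally connected complex variety, then $H_2(\C X;\Z)$ is generated by classes of rational curves.
\end{itemize}
\end{cor}
\noindent
Corollary \ref{corfields} is proved in \S\ref{pffields}. Statement (a) was conjectured by Hassett and Tschinkel, who proved it at places of good reduction \cite{HT}. The last statement of (b) was conjectured by Lang \cite{L}. Statement (c) contains the integral Hodge conjecture for curve classes on $X$, which Voisin \cite{Vo} derived from the Tate conjecture for surfaces.

\section{Small poles}\label{poles}
In this section, a device used in all the proofs is set up. It replaces a bounded $(0,1)$-form by the $\db$-derivatives of many cut-off poles.

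\subsection{Cells and disks}
Let $\Sigma$ be a closed connected Riemann surface with an antiholomorphic involution, and let $\R\Sigma$ be its fixed set. Let $S\subset\Sigma-\R\Sigma$ be a non-empty compact invariant subsurface. Fix an invariant triangulation of $S$ in which each triangle is disjoint from its conjugate and lies in the domain of a holomorphic coordinate $s$. All choices below are made on one triangle of each conjugate pair, and are carried to the other by conjugation. Vector bundles are given fixed frames over the triangles, and $(0,1)$-forms are identified with their coefficients of $d\bar s$.

For $\ep>0$, a \emph{cell} is a square of the $\ep$-grid in the coordinate $s$ which is contained in the triangle. The part of $S$ outside the cells has area tending to $0$ with $\ep$. In the interior of each cell we place a fixed number of disjoint disks
$$
D_p=\{|s-p|\le\rho\ep\},
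$$
with $\rho>0$ independent of $\ep$. Fix a smooth function $\chi$ which has compact support in the open unit disk and equals $1$ near $0$. Put
$$
\chi_p=\chi\Bigl(\frac{s-p}{\rho\ep}\Bigr),\qquad
\theta_p=\frac{\chi_p}{s-p},\qquad
\beta_p=\frac{1}{s-p}\,\frac{\partial\chi_p}{\partial\bar s}.
$$
Then $\beta_p$ is smooth and vanishes near $p$, and $\db\theta_p=\beta_p$ away from $p$. As distributions, $\db\theta_p=\pi\delta_p+\beta_p$. Hence
\begin{equation}\label{beta}
\int\beta_p\,dA=-\pi,\qquad \beta_p=O(\ep^{-2}),\qquad
\theta_p=O(\ep^{-1})\ \text{ on }\operatorname{supp}\beta_p .
\end{equation}

\subsection{Averaging}
\begin{lma}\label{lmaweak}
Let $e_\ep$ be bundle-valued $(0,1)$-forms supported in $S$, possibly depending on further parameters. Assume that they are uniformly bounded, and that $\int_q e_\ep\,dA=o(\ep^2)$ uniformly in the cell $q$ and in the parameters.

Let $Q_t$, $0\le t\le1$, be a norm-continuous family of bounded operators from $L^4$ to $W^{1,4}$, or to the sum of $W^{1,4}$ and a finite-dimensional space. Then $Q_te_\ep\to0$ in the H\"older norm $C^{1/4}$, uniformly in $t$ and in the parameters.
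\end{lma}
\begin{proof}
Pair $e_\ep$ with a continuous test section, and on each cell replace the test section by its value at the center. This shows that $e_\ep\to0$ weakly in $L^4$, along any sequence of parameters. The inclusion $W^{1,4}\subset C^{1/4}$ is compact, and the lemma follows.
\end{proof}

\begin{rmk}\label{rmkvary}
We shall also let the complex structure depend smoothly on $t$. Local holomorphic coordinates $s_t$ can then be chosen to depend smoothly on $t$, see \cite{AB}. So can holomorphic frames of a family of line bundles. The cells and the centers $p$ are fixed by means of $s_0$, while $D_p$, $\theta_p$, $\beta_p$ and $dA$ are defined by means of $s_t$. For small $\rho$, the disks stay disjoint and inside their cells. Equation \eqref{beta} and Lemma \ref{lmaweak} then hold uniformly in $t$, with the same proofs.
\end{rmk}

\section{Links in projective space}
In this section, Theorem \ref{thmlinks} is proved. The shade number is used to construct a flexible isotopy, which is then made algebraic.

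\subsection{The shade number}
We recall the facts from \cite{E} that we need. Let $Y=\C P^3-\R P^3$, and let $[F]\in H_2(Y)$ be the class of a small normal sphere of $\R P^3$. Intersection with the shade, divided by $2$, is a homomorphism
$$
\sh\colon H_2(Y)\to\tfrac12\Z .
$$
It takes the value $\pm1$ on $[F]$, and the value $\pm\frac12$ on a line without real points. Conjugation maps $[F]$ to $-[F]$.

If $n$ is a non-vanishing normal field along $\R V$, then shifting $\C V$ along $in$ gives a class $[\C V_n]\in H_2(Y)$, and
\begin{equation}\label{Cw}
\EW(V)=\wra(\R V,n)+\sh[\C V_n].
\end{equation}
Here $\wra$ is the sum of the self-linking numbers of the components. The right-hand side is independent of $n$, and it is invariant under rigid isotopy. The class $[\C V_n]$ is defined in the same way for a flexible curve. It is constant along a path of flexible curves, if $n$ varies continuously.

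\subsection{Flexible sections and stabilizations}
Let $L$ be a real holomorphic line bundle of degree $d$ on $\Sigma$. A smooth real section $\sigma$ of $L^{\oplus4}$ is \emph{flexible} if it is holomorphic near $\R\Sigma$, has no zeros, and $[\sigma]$ is a flexible curve. Away from $\R\Sigma$, this means that $\RE\sigma$ and $\IM\sigma$ are linearly independent, in any local frame of $L$.

\begin{lma}\label{lmaopen}
Let $\sigma_t$ be a compact family of flexible sections, all holomorphic on a neighborhood $U$ of $\R\Sigma$. There is $\delta>0$ with the following properties.
\begin{itemize}
\item[(a)] If a smooth real section $\xi$ is holomorphic on $U$ and uniformly $\delta$-close to some $\sigma_t$, then it is flexible.
\item[(b)] Let $\xi$ be as in {\rm(a)}. Let $D_p$ be $k$ conjugate pairs of disjoint disks away from $\R\Sigma$, and let $c_p\in\C^4$ satisfy $\Delta(\xi(s),c_p)>0$ for all $s\in D_p$. If
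$$
\sigma'=\xi+\sum_pc_p\theta_p
$$
is real and meromorphic, then $[\sigma']$ is a morphism of degree $d+2k$ without real singularities. Its shifted class in $H_2(Y)$ is that of $[\xi]$ plus $2k$ times the class of a positive line.
\end{itemize}
\end{lma}
\begin{proof}
By the Cauchy estimates, $\xi$ is $C^1$-close to $\sigma_t$ near $\R\Sigma$. Hence $[\xi]$ embeds $\R\Sigma$. Take a real coordinate $s=x+iy$ and a real frame at a point of $\R\Sigma$. The vectors $\RE\xi$ and $y^{-1}\IM\xi$ extend continuously to $y=0$, where they equal $\xi$ and $\partial\xi/\partial s$. They are therefore independent on a collar of $\R\Sigma$ which does not depend on $\xi$. Outside this collar, independence of $\RE\xi$ and $\IM\xi$ is a $C^0$-open condition. This proves (a).

In (b), $\sigma'=\xi$ outside the disks. For $s\in D_p$, the point $[\sigma'(s)]$ lies on the positive line spanned by $\xi(s)$ and $c_p$, so it is well defined and non-real. Hence $\sigma'$ is a flexible holomorphic section of $L(\sum p)^{\oplus4}$.

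To find its class, first shrink the support of $\chi_p$, and then deform $\xi$ to be constant on that support. These homotopies take place in $Y$. They turn $[\sigma']|D_p$ into the connected sum of $[\xi]|D_p$ and a positive line.
\end{proof}

\begin{lma}\label{lmastab}
\begin{itemize}
\item[(a)] In degree at least $2g+3$, a morphism $\Sigma\to P^3$ without real singularities can be perturbed to an embedding. A path of such morphisms whose endpoints are embeddings can be perturbed to a rigid isotopy with the same endpoints.
\item[(b)] Every link has $k$-fold stabilizations for all large $k$. They have the topological type of $V$, degree $d+2k$, and encomplexed writhe $\EW(V)+\kappa k$. Here $\kappa/2$ is the shade number of a positive line.
\end{itemize}
\end{lma}
\begin{proof}
(a) In these degrees, any divisor of degree at most $4$ imposes independent conditions on sections. For two non-real and non-conjugate points to have the same image is therefore a condition of real codimension $6$, and the points depend on $4$ real parameters. Failure to be an immersion at a non-real point has real codimension $6$, and the point depends on $2$ real parameters. So neither occurs in a generic $1$-parameter family. All other singularities are real.

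(b) A conjugate pair of principal parts $c/(s-p)$ defines a real class in $H^1(L^{\oplus4})$. Consider only those with $\Delta(\sigma(p),c)>0$. At each non-real point $p$, these vectors $c$ form a non-empty open set which is invariant under $\C^*$. By Serre duality, their classes span the real part of $H^1$, even if finitely many points $p$ are excluded.

Hence, for large $k$, we can choose pairs $(p_j,c_j)$, $j=1,\dots,k$, with the points $p_j$ and their conjugates all distinct, and with the following property. The index set contains two disjoint subsets such that, for each of them, the classes of the complex multiples of the $c_j$ span. A generic linear relation among the classes then involves a non-zero multiple of every $c_j$. Such a relation gives a section $\tau$ as in Definition \ref{dfnstab}.

For any such $\tau$, with residues $c_p$, we have
$$
\sigma+\mu\tau=\Bigl(\sigma+\mu\bigl(\tau-\sum c_p\theta_p\bigr)\Bigr)+\sum\mu c_p\theta_p .
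$$
Lemma \ref{lmaopen} applies if the disks and $\mu$ are small. The remaining statements follow from it, from (a), and from \eqref{Cw}.
\end{proof}

\subsection{Flexible isotopies}
\begin{prp}\label{prpflex}
Let $V_0$ and $V_1$ have the same degree, topological type and encomplexed writhe. Then there is a smooth path $(\Sigma_t,L_t)$ of real holomorphic structures on a fixed surface and line bundle, constant near $\R\Sigma$, and a path of flexible sections $\sigma_t$, such that $\sigma_0$ and $\sigma_1$ are holomorphic and define $V_0$ and $V_1$.
\end{prp}
\begin{proof}
Let $\sigma_0$ and $\sigma_1$ define the two links. The isotopy of the real parts gives a diffeomorphism $\R V_0\to\R V_1$, which we may take real analytic. The quotients of $\C V_0$ and $\C V_1$ by conjugation are compact connected surfaces with the same Euler characteristic, orientability and number of boundary components. In the orientable case, the diffeomorphism respects the boundary orientations up to a common sign. Hence it extends to a real orientation preserving diffeomorphism $\C V_0\to\C V_1$ which is holomorphic near the real part. We use it to identify both surfaces with one surface $\Sigma$.

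Lift the isotopy to a path of nowhere vanishing real sections of $L_0^{\oplus4}$ over $\R\Sigma$, starting at $\sigma_0$. Comparing its endpoint with $\sigma_1$ gives an isomorphism $L_0\to L_1$ over $\R\Sigma$. After approximation, the isomorphism and the path are real analytic, and so they extend holomorphically to a collar.

Extend the isomorphism to a smooth real homomorphism over $\Sigma$. Its zeros can be collected at a single pair of conjugate points, and these two zeros have the same index. Since $\deg L_0=\deg L_1$, this index is $0$. So we obtain a smooth real isomorphism. We now have two real holomorphic structures on one surface and one line bundle, and they agree near $\R\Sigma$. Convex combinations of invariant metrics and connections join them by a path which is constant near $\R\Sigma$. The flexible sections are the same for all structures in this path.

On a thin collar, the complexified path consists of flexible sections, as in the proof of Lemma \ref{lmaopen}. By homotopy extension, $\sigma_0$ is therefore joined through flexible sections to a section $\sigma$ which equals $\sigma_1$ near $\R\Sigma$.

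Away from $\R\Sigma$, flexible sections are sections of a bundle over the quotient surface whose fiber is the Stiefel manifold of $2$-frames in $\R^4$. This fiber is homotopy equivalent to $S^3\times S^2$. Thus we may deform $\sigma$ so that it equals $\sigma_1$ outside one pair of conjugate disks. On one of these disks, the two sections differ by an element $m\in\pi_2(S^3\times S^2)=\Z$.

A generator of this group is $\{e_1+in\colon n\in e_1^\perp,\ |n|=1\}$, which maps to $\pm[F]$ in $Y$. Conjugation reverses both $[F]$ and the orientation of $\Sigma$. Hence the shifted classes of $[\sigma]$ and $[\sigma_1]$ differ by $\pm2m[F]$. Both terms of \eqref{Cw} are constant along the path from $\sigma_0$ to $\sigma$. It follows that $\EW(V_0)-\EW(V_1)=\pm2m$. So $m=0$, and $\sigma$ can be deformed to $\sigma_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thmlinks}}\label{pflinks}
The conditions are necessary by Lemma \ref{lmastab} (b). Conversely, assume that they hold. After one $k$-fold stabilization of each link, with the same $k$, we may assume that $d\ge2g+3$.

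Take $(\Sigma_t,L_t,\sigma_t)$ as in Proposition \ref{prpflex}. Since $H^1(L_t)=0$, the operators $\db_t$ on $L_t^{\oplus4}$ have real right inverses $Q_t\colon L^4\to W^{1,4}$ which depend continuously on $t$. Let $S$ be the complement of a thin open collar of $\R\Sigma$, so that $h_t=\db_t\sigma_t$ is supported in $S$. We use the construction of Section \ref{poles} and Remark \ref{rmkvary}, with two disks $D_{p_+}$ and $D_{p_-}$ in each cell.

The product of a triangle and $[0,1]$ is contractible. Hence there is a continuous $\C^4$-valued function $w_t(s)$ on it with $\Delta(\sigma_t,w_t)>0$. Since $\Delta$ is quadratic in its second argument, we can fix $M$ so large that
\begin{equation}\label{ample}
\Delta\bigl(\sigma_t,\tfrac12h_t\pm Mw_t\bigr)>0
\end{equation}
on every triangle, for both signs and all $t$. For the two disks in a cell $q$, put
$$
c_{p_\pm}(t)=\frac1\pi\int_q\bigl(\tfrac12h_t\pm Mw_t\bigr)\,dA .
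$$
By \eqref{beta}, the form
$$
e_{\ep,t}=-\sum_pc_p(t)\beta_p-h_t
$$
is uniformly bounded and has integral $0$ over each cell. By Lemma \ref{lmaweak},
$$
\xi_t=\sigma_t+Q_te_{\ep,t}
$$
converges uniformly to $\sigma_t$ as $\ep\to0$. Moreover $\db_t\xi_t=-\sum c_p(t)\beta_p$. Hence $\xi_t$ is smooth, and
$$
\sigma'_t=\xi_t+\sum_pc_p(t)\theta_p
$$
is a real meromorphic section.

Let $\ep$ be small. By \eqref{ample} and uniform continuity, $\Delta(\xi_t(s),c_p(t))>0$ for all $s\in D_p$ and all $t$. By Lemma \ref{lmaopen}, $[\sigma'_t]$ is a path of morphisms of constant degree without real singularities.

For $t=0,1$, the section $\sigma_t$ is holomorphic. So $\tau_t=\sigma'_t-\sigma_t$ is meromorphic, with residues $c_p(t)$. For $0<\mu\le1$,
$$
\sigma_t+\mu\tau_t=\bigl(\sigma_t+\mu(\xi_t-\sigma_t)\bigr)+\sum_p\mu c_p(t)\theta_p .
$$
The first term is at least as close to $\sigma_t$ as $\xi_t$ is, so Lemma \ref{lmaopen} applies for all these $\mu$. Thus $[\sigma'_t]$ is joined to a stabilization of $V_t$, for $t=0,1$, through morphisms without real singularities. Lemma \ref{lmastab} (a) turns the resulting path between the two stabilizations into a rigid isotopy.\qed

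\section{Rationally connected ambient spaces}
In this section, the lines of the preceding proof are replaced by local families of rational curves, and Theorem \ref{thmamb} is proved. We write $P^1=\C\cup\{\infty\}$.

\subsection{Sprays}
Let $\pi\colon\XX\to\Sigma$ be a holomorphic map of complex manifolds. A \emph{spray} on an open set $U\subset\XX$ is a holomorphic map
$$
\Phi\colon U\times P^1\to\XX,\qquad \Phi(y,0)=y,\qquad \pi\Phi(y,z)=\pi(y).
$$
Its \emph{velocity} is the vertical vector field $\partial_z\Phi(y,0)$.

We use the following standard facts about a smooth projective rationally connected complex variety $X$, see \cite[Chapters II and IV]{K} and \cite[Chapter 4]{De}.
\begin{itemize}
\item $X$ is simply connected.
\item Rational connectedness is preserved in smooth projective families.
\item Through every point of $X$ there is a map $\phi\colon P^1\to X$ with $\phi^*TX$ ample.
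\item Deformations of such a map are unobstructed, also within a smooth family of varieties.
\end{itemize}

\begin{lma}\label{lmaspray}
Let $\pi$ be a projective morphism, and let $x$ be a point of a smooth rationally connected fiber $X$. Then the velocities of sprays defined near $x$ span $T_xX$.

Suppose moreover that $\XX=\Sigma\times X$, where $X$ is real of dimension at least $3$, and that $x\notin\R X$. Then the same holds for sprays whose images miss $\Sigma\times\R X$.
\end{lma}
\begin{proof}
Let $\mathcal M$ be the manifold of maps $\phi\colon P^1\to X$ with $\phi(0)=x$ and $\phi^*TX$ ample. For these maps, $H^1(\phi^*TX(-2))=0$. Hence $\phi\mapsto\phi'(0)$ is a submersion on $\mathcal M$, and so is $\phi\mapsto\phi(z)$ for each $z\ne0$. By the first submersion, the vectors $\phi'(0)$ span $T_xX$ as $\phi$ ranges over any dense subset of $\mathcal M$. In the real case, $\R X$ has codimension at least $3$. By the second submersion and Sard's theorem, a dense set of maps $\phi$ then misses $\R X$.

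Since $H^1(\phi^*TX(-1))=0$, evaluation at $0$ is a submersion, at $\phi$, from the space of maps of $P^1$ into fibers of $\pi$ to $\XX$. A local holomorphic section of this evaluation map through $\phi$ is a spray with velocity $\phi'(0)$ at $x$. If $\phi$ misses $\R X$, then so do the nearby curves.
\end{proof}

\subsection{Making a section holomorphic}
Let $\Sigma$ and $S$ be as in Section \ref{poles}, and let $\XX$ have an antiholomorphic involution covering that of $\Sigma$. The next proposition also holds without involutions, with the same proof.

\begin{prp}\label{prpmain}
Let $u_t$, $0\le t\le1$, be a smooth family of smooth real sections of $\pi$ which are holomorphic outside $S$. Let $\mathcal F$ be a conjugation invariant collection of sprays. Assume that their velocities span the vertical tangent space at $u_t(s)$, for all $s\in S$ and all $t$.

Then there are the following data, all compatible with conjugation:
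\begin{itemize}
\item a continuous family of continuous sections $v_t$, as close to $u_t$ as we wish;
\item finitely many disjoint disks $D_p\subset S$, and sprays $\Phi_p\in\mathcal F$;
\item closed intervals $I_p\subset[0,1]$ such that $v_t(D_p)$ lies in the domain of $\Phi_p$ for $t\in I_p$;
\item continuous functions $\lambda_p\colon[0,1]\to\C$ with support in the relative interior of $I_p$.
\end{itemize}
They are such that $v_t$ is holomorphic off the supports of the $\beta_p$, and the section
\begin{equation}\label{ansatz}
f_t=\begin{cases}
\Phi_p\bigl(v_t,\lambda_p(t)\theta_p\bigr)&\text{on }D_p,\text{ if }\lambda_p(t)\ne0,\\
v_t&\text{elsewhere}
\end{cases}
\end{equation}
is holomorphic for every $t$. For those $t$ for which $u_t$ is holomorphic, $v_t=u_t$ and all $\lambda_p(t)$ vanish.
\end{prp}

\begin{proof}
The proof has four steps. We often omit $t$ from the notation. All estimates are uniform in $t$.

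\smallskip
\emph{Step 1: coordinates near $u_t$.}
Since $u_t$ is a smooth section, $\pi$ is a submersion along it. Identify the pullbacks of the vertical tangent bundle under the maps $u_t$ with one complex vector bundle $E$ on $\Sigma$, compatibly with conjugation. Let $n$ be the rank of $E$, and fix a real Dolbeault operator $\db_E$ on it.

Locally in $(s,t)$, there are smooth families of holomorphic maps from a neighborhood of $u_t(s)$ in $\pi^{-1}(s)$ to $E_s$, which send $u_t(s)$ to $0$ and have the identity as derivative there. Average these maps with a partition of unity in $(s,t)$, and with their conjugates. Then invert. This gives real fiber preserving maps $\Psi_t$ from a neighborhood of the zero section of $E$ to $\XX$. They are smooth, holomorphic on each fiber, and satisfy $\Psi_t(0)=u_t$.

Let $v=\Psi(\xi)$, where $\xi$ is a small section of $E$. The form $\db v$ is vertical, because $\pi v$ is the identity. Since $\Psi$ is holomorphic on the fibers,
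\begin{equation}\label{semilin}
(\partial_\xi\Psi)^{-1}\,\db v=\db_E\xi+G(\xi).
\end{equation}
Here $G(\xi)(s)=G(s,\xi(s))$ is smooth, is holomorphic in $\xi(s)$, and contains no derivatives of $\xi$. Also $G(0)=\db u$, which is supported in $S$.

\smallskip
\emph{Step 2: the equation for $\xi$.}
For a spray $\Phi$ and small $z$, let
$$
Z(y,z)=(\partial_y\Phi)^{-1}\partial_z\Phi .
$$
This is a vertical vector at $y$, and $Z(y,0)$ is the velocity. Consider \eqref{ansatz} on $D_p$. Away from $p$,
$$
\db f=\partial_y\Phi_p\cdot\db v+\partial_z\Phi_p\cdot\lambda_p\beta_p .
$$
Assume that $\lambda_p\theta_p$ is small on the support of $\beta_p$. Then $f$ is holomorphic away from the centers $p$, provided that
\begin{equation}\label{eqv}
\db v=-\sum_p\lambda_p\beta_p\,Z_p(v,\lambda_p\theta_p).
\end{equation}
Equation \eqref{eqv} also implies that $v$ is holomorphic near each center. There, $f=\Phi_p(v,\lambda_p/(s-p))$ is a composition of holomorphic maps, because $\Phi_p$ is defined for all $z\in P^1$. It therefore suffices to solve \eqref{eqv}.

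By compactness, we can choose the triangulation of $S$, and finitely many closed intervals $I_l$ whose relative interiors cover $[0,1]$, with the following property. For each triangle and each $l$, there are sprays $\Phi_{l1},\dots,\Phi_{ln}$ in $\mathcal F$ whose velocities form a basis at $u_t(s)$, for all $s$ in the triangle and all $t\in I_l$. Let $\psi_l(t)$ be a partition of unity with supports in the relative interiors of the $I_l$. Write
$$
\tilde Z_{lj}(s,\xi,z)=(\partial_\xi\Psi)^{-1}Z_{lj}(\Psi(\xi),z)\in E_s .
$$
Place one disk in each cell for each pair $(l,j)$, and assign to it the spray $\Phi_{lj}$ and the interval $I_l$.

A \emph{control} is a bounded real $E$-valued $(0,1)$-form $a$ supported in $S$. For $t\in I_l$, expand it on each triangle as
$$
a=\sum_ja_{lj}\,\tilde Z_{lj}(s,0,0).
$$
For the disk $D_p$ of type $(l,j)$ in the cell $q$, put
$$
\lambda_p=\frac{\psi_l(t)}{\pi}\int_qa_{lj}\,dA .
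$$
Then $\lambda_p=O(\ep^2)$. By \eqref{beta}, $\lambda_p\beta_p=O(1)$, and $\lambda_p\theta_p=O(\ep)$ on the support of $\beta_p$. Define
\begin{align*}
R_\ep(\xi,a)&=-\sum_p\lambda_p\beta_p\,\tilde Z_p(s,\xi,\lambda_p\theta_p),\\
R_0(\xi,a)&=\sum_{l,j}\psi_l(t)\,a_{lj}\,\tilde Z_{lj}(s,\xi,0).
\end{align*}
Note that $R_0(0,a)=a$. By \eqref{semilin}, Equation \eqref{eqv} reads
\begin{equation}\label{eqxi}
\db_E\xi+G(\xi)=R_\ep(\xi,a).
\end{equation}

\smallskip
\emph{Step 3: the limit equation.}
For $\ep=0$, Equation \eqref{eqxi} has the solution $\xi=0$, $a=a^0$, where $a^0=\db u$. Its linearization at this solution is
$$
\Lambda(\xi,b)=\db_E\xi+A\xi-b,\qquad
A=\partial_\xi\bigl(G-R_0(\cdot,a^0)\bigr)\big|_{\xi=0}.
$$
The coefficient $A$ is bounded, so $\db_E+A\colon W^{1,4}\to L^4$ is a Fredholm operator.

We claim that its cokernel is spanned by bounded forms supported in $S$. Let $\eta\in L^{4/3}$ annihilate the image and all such forms. Then $\eta=0$ on $S$. Outside $S$, the coefficient $A$ equals the smooth complex linear term $\partial_\xi G|_{\xi=0}$. Hence $\eta$ annihilates the image of the smooth Dolbeault operator $\db_E+\partial_\xi G|_{\xi=0}$. By Weyl's lemma, $\eta$ is a holomorphic section of the Serre dual bundle. It vanishes on an open set and $\Sigma$ is connected, so $\eta=0$. This proves the claim.

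Taking real parts gives the same statement for real sections, to which we now restrict. Surjectivity is an open condition. So there is one finite-dimensional space $\mathcal H$ of controls such that
$$
\Lambda_t\colon W^{1,4}\oplus\mathcal H\to L^4
$$
is onto for all $t$. Choose right inverses $Q_t$ which depend continuously on $t$.

\smallskip
\emph{Step 4: the solution for small $\ep$.}
For $\zeta=(\xi,b)$ in a small ball of $C^{1/4}\oplus\mathcal H$, and for $\ep\ge0$, let
$$
N_\ep(\zeta)=G(\xi)-A\xi+b-R_\ep(\xi,a^0+b)\in L^\infty,\qquad
\Xi_\ep(\zeta)=-QN_\ep(\zeta).
$$
A fixed point of $\Xi_\ep$ lies in $W^{1,4}\oplus\mathcal H$ and satisfies $\Lambda\zeta+N_\ep(\zeta)=0$. This is Equation \eqref{eqxi} with $a=a^0+b$.

We have $N_0(0)=0$ and $DN_0(0)=0$, and the second derivative of $N_0$ is bounded. Hence, for every sufficiently small $\delta>0$, the map $\Xi_0$ fixes $0$ and has Lipschitz constant at most $\frac14$ on the ball of radius $\delta$.

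We claim that $\Xi_\ep\to\Xi_0$ on this ball, uniformly and together with first derivatives. The difference $N_\ep-N_0=R_0-R_\ep$ is uniformly bounded and supported in $S$. On a cell $q$, the section $\xi$ oscillates by $O(\ep^{1/4})$. The third argument of $\tilde Z_p$ is $O(\ep)$ wherever $\beta_p\ne0$. Using $\int\beta_p\,dA=-\pi$ and the definition of $\lambda_p$, we find
\begin{align*}
\int_qR_\ep\,dA
&=\sum_{p\in q}\pi\lambda_p\,\tilde Z_p(p,\xi(p),0)+O(\ep^{9/4})\\
&=\int_qR_0\,dA+O(\ep^{9/4}).
\end{align*}
Lemma \ref{lmaweak} now gives $\Xi_\ep-\Xi_0\to0$.

The derivative of $R_\ep$ in a unit direction $(\xi',b')$ consists of three terms. In the first, $\tilde Z_p$ is replaced by $\partial_\xi\tilde Z_p\cdot\xi'$. In the second, the factor $\lambda_p$ is replaced by the number $\lambda_p'$ determined by $b'$. The computation above applies to both, since $\xi'$ is bounded in $C^{1/4}$, and it compares them with the two terms of $DR_0$. The third term is
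$$
-\sum_p\lambda_p\beta_p\,\partial_z\tilde Z_p\cdot\lambda'_p\theta_p=O(\ep).
$$
So Lemma \ref{lmaweak} applies to the derivatives as well, and the claim follows.

For small $\ep$, the map $\Xi_\ep$ is thus a contraction of the $\delta$-ball. Its fixed point depends continuously on $t$. It gives a solution $v_t=\Psi_t(\xi_t)$ of \eqref{eqv} of class $W^{1,4}$. The chain rule used in Step 2 is valid in this class, and a continuous weakly holomorphic map is holomorphic. So $f_t$ is holomorphic. Finally, if $u_t$ is holomorphic, then $a^0=0$ and $N_\ep(0)=0$, and the fixed point is $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmamb}}\label{pfamb}
Let $\Sigma=\C B$ and $\XX=\Sigma\times\C X$. Let $u_t$ be a path of flexible curves, regarded as sections, and let $S$ be the complement of a thin open collar of $\R B$. Let $\mathcal F$ consist of the sprays which miss $\Sigma\times\R X$. By Lemma \ref{lmaspray}, Proposition \ref{prpmain} applies.

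The resulting maps $f_t$ are real and holomorphic, hence real morphisms. They have no real singularities. Near $\R B$ this follows as in Lemma \ref{lmaopen} (a), using real local coordinates on $X$. On the disks with $\lambda_p\ne0$, the map $f_t$ takes values in images of sprays from $\mathcal F$. Everywhere else it is close to $u_t$.

(a) Approximate the embedding by a real analytic one, and complexify it on a thin collar. The space $\C X-\R X$ is simply connected, since $\C X$ is and $\R X$ has codimension at least $3$. Hence there is no obstruction to extending the map to a flexible curve $u$. Apply the preceding paragraph to the constant path $u_t=u$. The morphisms obtained converge to $u$ uniformly on a collar, and hence in the $C^\infty$-topology on $\R B$.

(b) Apply the first paragraph to the given path. Its endpoints are holomorphic, so they are unchanged and $\lambda_p(0)=\lambda_p(1)=0$. For $t\in I_p$, let $w_p(t)$ be the cycle in $X$ defined by the map
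$$
z\mapsto\Phi_p(v_t(p),z).
$$
Extend $w_p$ to $[0,1]$ so that it is locally constant outside $I_p$. These cycles have no real points. Put
$$
C_t=f_{t*}[B]+\sum_{\{p\colon\lambda_p(t)=0\}}w_p(t).
$$

This real cycle depends continuously on $t$. Indeed, for $t\in I_p$, let $D'$ be a smaller disk around $p$ on which $\chi_p=1$. The part of $C_t$ coming from $D'$ and $w_p$ is the image of the curve
$$
\{(s,z)\in D'\times P^1\colon (s-p)z=\lambda_p(t)\}
$$
under the holomorphic map $(s,z)\mapsto\Phi_p(v_t(s),z)$. These curves form a continuous family of cycles. For $\lambda_p(t)=0$, the curve is $(D'\times\{0\})\cup(\{p\}\times P^1)$. Outside the support of $\lambda_p$, continuity is clear.

Let $W_t=\sum_pw_p(t)$. Then $C_t$ is a weak rigid isotopy from $f_{0*}[B]+W_0$ to $f_{1*}[B]+W_1$. Following it by $f_{1*}[B]+W_{1-t}$ proves (b), with $W=W_0$.\qed

\section{Generalizations}
In this section, the product $\Sigma\times X$ is replaced by a fibration which may have singular fibers.

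\subsection{Proof of Theorem \ref{thmtight}}\label{pftight}
If $K=\C B$, then $u$ is algebraic and there is nothing to prove. Assume that $K\ne\C B$.

We first remove the conditions on jets, as in \cite{HT}. Add the conjugates of the $b_i$ to the list. Blow up the points $u(b_i)$, lift $u$, and repeat this, $r+1$ times in all. The lifted section meets the fiber over $b_i$ at a smooth point of that fiber, on the last exceptional divisor. Any section close to it does the same, and so projects to a section with the $r$-jet of $u$ at $b_i$. It therefore suffices to prove uniform approximation.

Next we extend $u$. The critical values of $\pi$ outside $K$ are finite in number and non-real. By the theorem of Graber, Harris and Starr \cite{GHS}, a proper morphism to a smooth complex curve with rationally connected general fiber has a section. Shrink the domain of $u$ so that its closure avoids these critical values. Then define $u$ near one point of each conjugate pair of them by such a section, and near the other point by conjugation.

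Choose a non-empty compact invariant subsurface $S$ which is disjoint from $K$ and from all critical values, and such that $u$ is defined on a neighborhood of the closure of $\C B-S$. Over $S$, the map $\pi$ is a smooth fiber bundle. Its fibers are rationally connected, hence connected and simply connected. Conjugation acts freely on $S$, and the quotient is a surface. So $u$ extends from a neighborhood of $\partial S$ to a smooth real section over $S$.

By Lemma \ref{lmaspray}, Proposition \ref{prpmain} applies to the constant family $u_t=u$ and the collection of all sprays. It gives real holomorphic sections which converge to $u$ uniformly on $\C B-S$. Since $\XX$ is projective, they are algebraic and defined over the ground field.\qed

\subsection{Proof of Corollary \ref{corfields}}\label{pffields}
In (a) and (b), choose a smooth projective model $\pi\colon\XX\to B$ of the variety.

(a) Weak approximation means that finitely many jets of formal sections, at distinct points $b_i$, are the jets of one algebraic section. A formal section passes through a point where $\pi$ is a submersion. So its jet is that of a local holomorphic section. Apply Theorem \ref{thmtight} over $\C$ with $K=\{b_1,\dots,b_m\}$.

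(b) Theorem \ref{thmtight} with $K=\emptyset$ gives a real section, that is, a rational point.

For the last statement, we must show that every hypersurface of degree $d\le n$ in $P^n$ over $\R(B)$ has a rational point. Such a hypersurface is a specialization of smooth Fano hypersurfaces. Hogadi and Xu \cite{HX} proved that, in characteristic $0$, every specialization of a rationally connected variety contains a geometrically irreducible rationally connected subvariety defined over the same field. A resolution of this subvariety has a rational point by the first statement.

(c) Since $\C X$ is simply connected, every class in $H_2(\C X;\Z)$ is represented by a smooth map $u\colon P^1\to\C X$. Apply Proposition \ref{prpmain}, without involutions, to $P^1\times\C X$ and $S=P^1$. As in the proof of Lemma \ref{lmaopen} (b), Formula \eqref{ansatz} shows that
$$
f_*[P^1]=u_*[P^1]+\sum_{\lambda_p\ne0}\Phi_p(v(p),\cdot)_*[P^1].
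$$
All terms other than $u_*[P^1]$ are represented by holomorphic maps of $P^1$.\qed

\section{Examples}
In this section, the results are illustrated in two cases.

\subsection{A stabilized line}
Let $\sigma(s)=(1,s,0,0)$ and $\tau(s)=(0,0,1,s)/(s^2+1)$. At the pole $s=i$, the residue of $\tau$ is proportional to $(0,0,1,i)$, and
$$
\Delta\bigl((1,i,0,0),(0,0,1,i)\bigr)=1 .
$$
The stabilization is the twisted cubic
$$
s\mapsto[s^2+1,\ s(s^2+1),\ \mu,\ \mu s],
$$
and its encomplexed writhe is $\kappa$. Its mirror image has the same degree and topological type, and encomplexed writhe $-\kappa$. By Theorem \ref{thmlinks}, stabilizations never make these two cubics rigidly isotopic.

\subsection{Quartic threefolds}
A smooth real quartic $X\subset P^4$ is Fano, and hence rationally connected. It is not rational, by the theorem of Iskovskikh and Manin. Nevertheless, by Theorem \ref{thmamb} (a), every knot in $\R X$ is isotopic to the real part of a rational curve on $X$.

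If $\R X=\emptyset$, then Corollary \ref{corfields} (b) gives a real morphism to $X$ from the conic $x^2+y^2+z^2=0$. This morphism is not constant, since $X$ has no real point. Hence $X$ contains a real curve of geometric genus $0$.

\end{document}
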